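\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Nm}{\operatorname{Nm}}

\begin{document}
\title[Covers of derived length three]{Beyond the Magnus kernel: pseudo-Anosov dynamics in covers of derived length three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite abelian covers cannot see the dynamics of a mapping class in the Magnus kernel. We show that covers of derived length three always can. For every prime $p$, a pseudo-Anosov element of the Torelli group of a closed or punctured surface has an eigenvalue off the unit circle on the homology of a cover whose deck group is a $p$-group of derived length at most three. For pseudo-Anosov braids a metabelian $p$-group suffices. This is a form of McMullen's conjecture that is uniform in the surface and in the mapping class. We deduce it from a theorem about arbitrary pseudo-Anosov maps: the twisted Alexander polynomial of some finite cover of derived length at most three determines the fibered face of the Thurston norm. Lowering the bound by one, either for surfaces or for braids, would prove that the Gassner representations are faithful.
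\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $S$ be a connected oriented surface of finite type with $\chi(S)<0$. It may be closed, and we treat boundary components as punctures. Put $F=\pi_1(S)$. For any group $G$ we write $G'$ for its commutator subgroup and $G=G_1\supset G_2\supset\cdots$ for its lower central series.

When $S$ has one boundary component, the mapping classes acting trivially on $F/F''$ form the \emph{Magnus kernel} $Mag(S)$. In genus at least two, Suzuki \cite{Suz} showed that this group is nontrivial and Church and Farb \cite{CF} showed that it is not finitely generated. McNeill \cite{M} filtered it by the subgroups $M_k(S)$ acting trivially on $F/(F')_k$, and proved that in genus at least three every successive quotient has infinite rank. Being infinite normal subgroups, all the $M_k(S)$ contain pseudo-Anosov classes \cite{I}. Such a class acts with finite order on the homology of every finite abelian cover. It is natural to ask how far down the derived series of $F$ one has to go before its dynamics become visible.

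Two questions of McMullen say what ``visible'' should mean.

The first \cite{Mc2} asks whether a pseudo-Anosov map $f$ always has a lift to a finite cover with homological spectral radius greater than $1$. This became known as McMullen's conjecture. It was proved by Liu \cite{L}, using the virtual specialness theorems of Agol and Wise, and independently by Hadari \cite{H2} for surfaces with boundary. Hadari's covers are solvable, but they are built from nilpotent covers whose class depends on $f$, so there is no uniform bound on their derived length. Earlier, Koberda \cite{K} and Hadari \cite{H1} had found covers on which $f$ acts with infinite order.

The second \cite{Mc1} asks whether the Alexander polynomial of a fibered $3$-manifold determines its Thurston norm. Dunfield \cite{D} showed that it need not even determine the fibered face. Friedl and Vidussi \cite{FV} showed that twisted Alexander polynomials do detect the norm, again through the work of Agol and Wise, and with no bound on the derived length of the cover.

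\subsection{Summary of results}

We work with the following covers.

\begin{definition}\label{D:admissible}
Let $N=F'$ if $S$ has genus zero, and $N=F_3$ otherwise. A finite quotient $Q$ of $F$, or the corresponding cover $S_Q$, is \emph{admissible} if its kernel is a characteristic subgroup containing $N'$. It is an \emph{admissible $p$-cover} if $Q$ is also a $p$-group.
\end{definition}

If $Q$ is admissible then $Q_3$ is abelian. Since $Q''\subset Q_3$, the derived length of $Q$ is at most three. In genus zero $Q$ is metabelian. Every homeomorphism of $S$ lifts to $S_Q$. Any two lifts have a common power, so they have the same homological spectral radius.

Our first result concerns McMullen's first question.

\medskip\noindent{\bf Theorem~\ref{T:radius}.}
\emph{Let $f$ be pseudo-Anosov, and suppose that some power of $f$ fixes a subspace of $H_1(S;\Q)$ of dimension at least $-\chi(S)$. Then for every prime $p$ there is an admissible $p$-cover on which $f$ has homological spectral radius greater than $1$.}
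\medskip

The hypothesis holds whenever $f$ acts on $H_1(S)$ with finite order. So the theorem applies to every pseudo-Anosov element of the Torelli group, in particular of any $M_k(S)$, and to every pseudo-Anosov braid.

The second result needs no hypothesis on the homological action, except that the mapping torus $M_f$ has $b_1\ge2$, so that its fibered face is not a point. That face is dual to Fried's rotation polytope $P$. The Alexander polynomial twisted by $Q$ determines a polytope $\Pi_Q\subset P$. Both are defined in Section~\ref{S:polytopes}. Dunfield's examples are those with $\Pi_1\neq P$.

\medskip\noindent{\bf Theorem~\ref{T:face}.}
\emph{Let $f$ be pseudo-Anosov with $b_1(M_f)\ge 2$. Then there is an admissible quotient $Q$ with $\Pi_Q=P$.}
\medskip

The Magnus kernel shows that the bound three in Theorem~\ref{T:radius} cannot be replaced by one. Replacing it by two would settle Birman's problem on the faithfulness of the Gassner representation (Remark~\ref{R:sharp}). We do not decide that problem. We also do not obtain the uniform form of McMullen's conjecture for every $f$. The case left open is that of a map whose action on $H_1(S)$ is quasi-unipotent of infinite order and which fails the hypothesis of Theorem~\ref{T:radius}. The degrees of our covers depend on $f$.

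The general plan is due to Hadari \cite{H2} and Liu \cite{L}: prevent cancellation at the vertices of $P$, then count vertices. The link with Mahler measure appears in work of Sun \cite{Sun}. Isolating the extremal terms of a twisted intersection number goes back to Bigelow \cite{Bi}, and degrees over solvable group rings were used by Harvey \cite{Ha} to bound the Thurston norm. The uniform bound comes from two further steps. Lemma~\ref{L:extremal} shows that a single commutator step beyond $N$ separates all extremal crossings of two embedded arcs. Section~\ref{S:algebra} passes from this infinite cover to a finite one without increasing the derived length. Virtual specialness is not used.

\subsection{Outline}

Section~\ref{S:arcs} is about arcs in the cover $S_N$. Section~\ref{S:magnus} introduces the two polytopes and the higher-order Magnus matrices, and bounds the growth of these matrices over $\Z[F/N']$ from below. Section~\ref{S:algebra} transfers the bound to finite covers. Section~\ref{S:main} proves the main theorems.

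\section{Embedded arcs and orderable covers}\label{S:arcs}

For a normal subgroup $L$ of $F$, let $S_L$ be the cover with fundamental group $L$. Put $G=F/N$. The groups $F/F'$ and $F_2/F_3$ are torsion free (see \cite{La} for closed surfaces), so $G$ is a torsion free nilpotent group. Given a nonzero homomorphism $\psi\colon F\to\Z$, order the factors of the central series $G\supset\ker\psi\supset G'\supset1$ lexicographically. This gives a bi-invariant order on $G$ in which $\psi(g)>0$ implies $g>1$.

\begin{lemma}\label{L:N}
\begin{enumerate}
\item A simple closed curve which represents an element of $N$ is null-homotopic.
\item Fix a prime $p$, and let $K(j)$ be generated by $N$ and all $p^j$-th powers in $F$. These are nested characteristic subgroups of $p$-power index, and $\bigcap_j K(j)'=N'$.
\item If $K$ is normal of finite index in $F$, then $\Z[F/K']$ has no zero divisors.
\end{enumerate}
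\end{lemma}

\begin{proof}
(1) An essential null-homologous simple closed curve bounds a compact subsurface of genus $h\ge1$, so it does not exist in genus zero. Its class in $F_2/F_3$ is $\pm\sum_{i\le h}a_i\wedge b_i$. If $S$ has punctures then $F_2/F_3=\Lambda^2H_1(S)$. If $S$ is closed we divide by the symplectic class, and $h$ is less than the genus of $S$. In both cases the class is nonzero.

(2) The group $G$ is finitely generated and nilpotent, so $F/K(j)$ is a finite $p$-group. It is torsion free, so $\bigcap K(j)=N$ by Gruenberg's theorem \cite{G}. Hence every compact subset of $S_N$ embeds in $S_{K(j)}$ for large $j$. It remains to see that a nonzero class $c\in H_1(S_N)=N/N'$ is nonzero in $H_1(S_{K(j)})$ for large $j$. If $S$ has punctures, retract it to a graph; a nonzero cycle in a graph stays nonzero under an embedding of its support. If $S$ is closed, then $G$ and $S_N$ have one end, so $c$ has nonzero intersection number with some closed curve. This persists in $S_{K(j)}$ for large $j$.

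(3) Let $g\in F$ have finite order modulo $K'$, and put $L=\langle g,K\rangle$. Then $L'\subset K$ because $L/K$ is cyclic. Since $L/L'$ is torsion free, $g\in L'\subset K$. Since $K/K'$ is torsion free, $g\in K'$. Thus $F/K'$ is torsion free, finitely generated and virtually abelian. By Farkas and Snider \cite{FS}, the rational group ring of a torsion free polycyclic-by-finite group has no zero divisors.
\end{proof}

The next lemma is the topological heart of the paper.

\begin{lemma}\label{L:extremal}
Let $a$ and $b$ be compact embedded PL arcs in $S$. Let $\tilde a,\tilde b$ be lifts to $S_N$ such that $\tilde a\cap g\tilde b=\emptyset$ for all $g<1$. Let $x,y\in\tilde a\cap\tilde b$, and let $a_{xy},b_{xy}$ be the subarcs of $\tilde a,\tilde b$ from $x$ to $y$. If $a_{xy}$ and $b_{xy}$ are homologous in $S_N$, then they are homotopic rel endpoints.
\end{lemma}

\begin{proof}
Triangulate $S$ so that $a$ and $b$ are subcomplexes and the images of $x,y$ are vertices, and lift the triangulation. Choose a finite subcomplex $Y\subset S_N$ which contains $\tilde a$, $\tilde b$ and a $2$-chain $D$ with $\partial D=a_{xy}-b_{xy}$.

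Order each fiber of $S_N\to S$ by declaring $v<gv$ for $g>1$. Call a function $u\colon Y\to\R$ \emph{monotone} if it is affine on simplices and strictly increasing on the vertices of $Y$ in each fiber. Monotone functions form a convex set. A monotone function is injective on every fiber. Indeed, if $z,gz\in Y$ with $g>1$, and $z$ is interior to the simplex $\tau$, then $\tau$ and $g\tau$ lie in $Y$; comparing values at their vertices gives $u(gz)>u(z)$.

As $a$ and $b$ are embedded, each fiber contains at most one point of $\tilde a$ and at most one of $\tilde b$. If it contains both, the hypothesis says that the point of $\tilde b$ is less than or equal to the point of $\tilde a$. Choosing values one fiber at a time, we find monotone functions $u_0,u_1$ with
\[
u_0=0\text{ on }\tilde a,\quad u_0\le0\text{ on }\tilde b,\qquad
u_1=0\text{ on }\tilde b,\quad u_1\ge0\text{ on }\tilde a .
\]
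For $t\in[0,1]$ put $u_t=(1-t)u_0+tu_1$ and $J_t=u_t^{-1}(0)$. Then $u_t\ge0$ on $\tilde a$ and $u_t\le 0$ on $\tilde b$, so $x,y\in J_t$.

The compact polyhedron $J_t$ embeds in $S$, because $u_t$ is monotone. A simple closed curve in $J_t$ therefore projects to a simple closed curve in $N$, which is null-homotopic by Lemma~\ref{L:N}(1). Conjugates of such curves generate the fundamental group of each component of $J_t$. So every loop in $J_t$ is null-homotopic in $S_N$.

Next, $x$ and $y$ lie in the same component of $J_t$. To see this, subdivide and write $D=D_++D_-$, with $\pm u_t\ge0$ on $D_\pm$. Then $a_{xy}-\partial D_+=b_{xy}+\partial D_-$ is a $1$-chain in $J_t$ with boundary $y-x$.

Thus $J_t$ determines one homotopy class of paths from $x$ to $y$ in $S_N$. This class is locally constant in $t$. For if $U$ is a neighborhood of $J_{t_0}$ in $Y$ which deformation retracts to $J_{t_0}$, then $J_t\subset U$ for $t$ near $t_0$. The class contains $a_{xy}$ at $t=0$ and $b_{xy}$ at $t=1$.
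\end{proof}

\section{Higher-order Magnus matrices}\label{S:magnus}

From now on $f$ is a pseudo-Anosov homeomorphism. Let $H$ be the largest torsion free quotient of $H_1(S;\Z)$ on which $f$ acts trivially, and let $N_H$ be the kernel of $F\to H$. The rank of $H$ is $b_1(M_f)-1$, and we assume that it is positive. When we replace $f$ by a power we keep the same $H$.

\subsection{The rotation polytope and the Alexander polytopes}\label{S:polytopes}

Fix a lift $\tilde f$ of $f$ to the cover $S_H$ with deck group $H$. It commutes with $H$. If $f^m(x)=x$, then $\tilde f^m$ moves a lift of $x$ by some $h\in H$. We call $v(x)=h/m\in H\otimes\R$ the \emph{drift} of $x$. A point is \emph{regular} if it is not a singularity of the invariant foliations.

\begin{theorem}[Fried \cite{Fr}, {\cite[Expos\'e 14]{FLP}}]\label{T:fried}
The drifts of regular periodic points are dense in a rational convex polytope $P\subset H\otimes\R$ with nonempty interior. This polytope contains the drift of every periodic point, including those on the circles obtained by blowing up the punctures. Under an identification $H_1(M_f;\R)\cong(H\otimes\R)\oplus\R$, the cone on $P\times\{1\}$ is dual to the cone on the fibered face containing $[S]$.
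\end{theorem}

Let $Q$ be admissible. Choose $k\geq1$ so that $f^k$ has a lift to $S_Q$ commuting with $Q$. Together with $\tilde f^k$, this gives a lift to the fiber product $S_Q\times_SS_H$. Let $\K$ be the fraction field of $\Z[H]$, and put
\[
V_Q=H_1(S_Q\times_SS_H;\Z)\otimes_{\Z[H]}\K=H_1(S;\K[Q]).
\]
Since $H\ne0$, the groups $H_0(S;\K[Q])$ and $H_2(S;\K[Q])$ vanish. So $V_Q$ has dimension $\delta=-\chi(S)|Q|$. Write
\[
\Delta_Q(t)=\det(t-f^k\mid V_Q)=t^\delta+a_1t^{\delta-1}+\dots+a_\delta .
\]
This is the Alexander polynomial of the mapping torus of $f^k$, twisted by $Q$. We will see in \eqref{E:charpoly} that $a_j\in\Z[H]$.

\begin{definition}
The \emph{Alexander polytope} $\Pi_Q\subset H\otimes\R$ is the convex hull of the points $h/(kj)$, where $h$ lies in the support of $a_j$.
\end{definition}

Thus $\Pi_Q$ is a cross-section of the cone of the Newton polytope of $\Delta_Q$ at its vertex $t^\delta$. The equality $\Pi_Q=P$ says that the Alexander cone dual to this vertex is exactly the fibered cone.

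For a nonzero $\psi\colon H\to\Z$, let $\deg$ denote the largest value of $\psi$ on the support of a group ring element. It extends to $\K$ and to its algebraic closure. By the theory of Newton polygons, $\max_{\Pi_Q}\psi$ is $1/k$ times the largest degree of an eigenvalue of $f^k$ on $V_Q$. It follows that $\Pi_Q$ does not depend on $k$ or on the lift to $S_Q$, and that it can only grow when we pass to a further cover. Changing $\tilde f$ translates $P$ and $\Pi_Q$ together. Replacing $f$ by a power dilates them together.

We always have
\begin{equation}\label{E:contain}
\Pi_Q\subset P .
\end{equation}
Indeed, the twisted Lefschetz formula \cite{J} expresses the trace of $f^{km}$ on $V_Q$ as a sum over fixed points $x$ of $f^{km}$, in which the term of $x$ is an integer multiple of the element $km\,v(x)\in H$. So this trace is supported in $kmP$. By Newton's identities, $a_j$ is supported in $kjP$.

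\subsection{Growth of Magnus matrices}\label{S:growth}

Fix a nonzero $\psi\colon H\to\Z$ and two distinct regular periodic points $o,o'$. Replace $f$ by a power fixing both. We take $o$ as the basepoint of $F$ and lift $f$ to all covers so that it fixes the basepoint. In particular $v(o)=0$.

Let $L\subset N_H$ be an $f$-invariant normal subgroup of $F$, and put
\[
W_L=H_1\big(S\setminus\{o'\},\,o\,;\,\Z[F/L]\big).
\]
A free basis of $\pi_1(S\setminus\{o'\},o)$ gives a basis $e_1,\dots,e_n$ of $W_L$ as a left $\Z[F/L]$-module. The number $n$ does not depend on $L$. The map $f$ acts semilinearly, meaning that $f(cw)=f(c)f(w)$. Its matrix is the Fox Jacobian reduced modulo $L$, which we call the \emph{higher-order Magnus matrix}.

The degree of a vector is the largest degree of a coordinate. Put
\[
h_L(m)=\max_i\deg f^m(e_i).
\]
As $f$ preserves $\psi$, we have $\deg f^m(w)\le\deg w+h_L(m)$. So $h_L$ is subadditive, and we may define
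\[
s(L)=\lim_{m\to\infty}\frac{h_L(m)}m=\inf_{m\ge1}\frac{h_L(m)}m .
\]
If $L\subset L_1$, then $h_L\ge h_{L_1}$ and $s(L)\ge s(L_1)$.

Suppose that $Q=F/L_0$ is admissible and $L=L_0\cap N_H$, so that $F/L$ embeds in $Q\times H$. If $f^k$ acts trivially on $Q$, its Magnus matrix defines a $\Z[H]$-linear map $A_Q$ of $\Z[Q\times H]^n$. Over $\K$, the exact sequences of the pairs $(S\setminus\{o'\},o)$ and $(S,S\setminus\{o'\})$ show that this module is built from $V_Q$ and two copies of $\K[Q]$, one for each of $o$ and $o'$. Therefore
\begin{equation}\label{E:charpoly}
\det(t-A_Q)=\Delta_Q(t)\,(t-1)^{|Q|}\,\det\big(t-qh\mid\K[Q]\big)
\end{equation}
for some $q\in Q$, where $h=k\,v(o')\in H$. The left side and the last two factors are monic polynomials over $\Z[H]$, so $\Delta_Q$ is one too. The degrees of the powers of $A_Q$ grow at the rate given by the largest degree of an eigenvalue. Hence
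\begin{equation}\label{E:finite}
s(L)=\max\Big\{\max_{\Pi_Q}\psi,\ \psi(v(o)),\ \psi(v(o'))\Big\}.
\end{equation}

In the infinite solvable cover we can see all of $P$.

\begin{proposition}\label{P:infinite}
$s(N')\ge\max_P\psi$.
\end{proposition}

\begin{proof}
By Theorem~\ref{T:fried} it suffices to show that $s(N')\ge\psi(v(y))$ for every regular periodic point $y\ne o,o'$. We use three standard facts \cite{FLP}. The half-leaves issuing from a regular periodic point are dense. Distinct periodic points never share a leaf. In the universal cover, a stable and an unstable leaf meet at most once.

Choose a segment $\beta$ of the unstable leaf of $y$ which contains $y$ and has both ends on the stable leaf of $o$. Join its ends to $o$ along that leaf. This gives a loop $\gamma$ at $o$ which misses $o'$. Likewise choose a stable segment $\alpha$ through $y$ with ends on the unstable leaf of $o'$, and close it up along that leaf to a loop $\gamma'$ at $o'$ which misses $o$.

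Fix a lift $\tilde\gamma'$. Intersection numbers in $S_{N'}$ define a linear map
\[
\lambda\colon W_{N'}\to\Z[F/N'],\qquad\lambda(w)=\sum_g(w\cdot g\tilde\gamma')\,g .
\]
By linearity, $\deg\lambda(f^m[\gamma])\le h_{N'}(m)+C$ for a constant $C$.

Let $m$ be a large multiple of the period of $y$, and put $b=f^m(\beta)$. The two stable pieces of $f^m(\gamma)$ lie close to $o$, so they miss $\gamma'$. The arc $b$ misses the unstable pieces of $\gamma'$. Therefore
\[
\lambda(f^m[\gamma])=\sum_{x\in\alpha\cap b}\pm\, g_x .
\]
Here $g_x\in F$ is defined in the universal cover: the chosen lift $\tilde b$ of $b$ meets the translate $g_x\tilde\alpha$ of the chosen lift of $\alpha$ at a point over $x$. The $g_x$ are distinct by the third fact above. The point $y$ is one of the crossings, and $\psi(g_y)=m\,\psi(v(y))+C'$ with $C'$ independent of $m$.

Order $G$ as in Section~\ref{S:arcs}, and let $g_0$ be the largest image of a $g_x$ in $G$. In $S_N$, the arcs $\tilde a=g_0\tilde\alpha$ and $\tilde b$ satisfy the hypothesis of Lemma~\ref{L:extremal}. Suppose that $g_x$ and $g_{x'}$ both map to $g_0$ and agree modulo $N'$. Then the subarcs of $\tilde a$ and $\tilde b$ between the two crossings form a loop which lifts to $S_{N'}$, and so is null-homologous in $S_N$. By Lemma~\ref{L:extremal} the loop is null-homotopic. Hence $g_x=g_{x'}$ and $x=x'$.

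So the terms lying over $g_0$ do not cancel in $\Z[F/N']$, and
\[
h_{N'}(m)+C\ \ge\ \psi(g_0)\ \ge\ \psi(g_y)=m\,\psi(v(y))+C'.
\]
Divide by $m$ and let $m\to\infty$.
\end{proof}

\section{Algebraic Tools}\label{S:algebra}

We keep the notation of Section~\ref{S:growth}. We will show that the growth rate $s(N')$ is attained in an admissible finite cover. The difficulty is that a growth rate involves all powers of $f$, whereas a finite quotient separates only finitely many group elements. We overcome this by finding a recurrence whose length does not depend on the cover.

\subsection{Characters which avoid a hypersurface}

Call a prime $\ell$ \emph{good} for an automorphism $U$ of a lattice if some power of $U$ is triangularizable over $\Q_\ell$. Good primes exist, since infinitely many primes split completely in any number field. If all eigenvalues of $U$ are roots of unity, then every prime is good.

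\begin{lemma}\label{L:character}
Let $\Lambda\cong\Z^\rho$, let $\ell$ be good for $U\in\operatorname{Aut}(\Lambda)$, and let $0\ne E\in\Z[\Lambda]$. Then $\Lambda$ has a character $\theta$ of $\ell$-power order such that $\theta(U^jE)\ne0$ for all $j\ge0$.
\end{lemma}

\begin{proof}
Replacing $U$ by $U^k$ and $E$ by $\prod_{0\le j<k}U^jE$, we may assume that $U$ is triangularizable. Choose coordinates $x_1,\dots,x_\rho$ on $\Lambda\otimes\Z_\ell$ so that $U$ preserves each submodule $x_1=\dots=x_i=0$. The diagonal entries of $U$ are units. So for $a\neq 0$, the position and the valuation of the first nonzero coordinate of $U^ja$ do not depend on $j$.

Let $\nu$ exceed this valuation for every nonzero difference $a$ of two elements in the support of $E$. Put $\phi(x)=\sum_i\ell^{(i-1)\nu}x_i$. For each such $a$, the first nonzero coordinate dominates the sum $\phi(U^ja)$, whose valuation is therefore less than $\rho\nu$. Define $\theta(x)=\exp(2\pi\sqrt{-1}\,\phi(x)/\ell^{\rho\nu+1})$. Then $\theta(U^ja)$ has order at least $\ell^2$.

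Thus the values of $\theta$ on the support of $U^jE$ lie in distinct cosets of the group $\mu_\ell$ of $\ell$-th roots of unity. Roots of unity of $\ell$-power order in distinct cosets of $\mu_\ell$ are linearly independent over $\Q$, because $[\Q(\mu_{\ell^e}):\Q(\mu_\ell)]=\ell^{e-1}$.
\end{proof}

\subsection{Recurrences over virtually abelian group rings}

Let $K$ be one of the subgroups $K(j)$ of Lemma~\ref{L:N}. Put
\[
\Lambda=K/K',\qquad R=\Z[F/K'],\qquad d=[F:K].
\]
The ring $R$ has no zero divisors, so $\deg(cw)=\deg c+\deg w$ for $c\in R$ and $w\in W_{K'}$.

The ring $R$ is a free left $\Z[\Lambda]$-module of rank $d$. Let $M(c)$ be the matrix of right multiplication by $c$, acting on row vectors, and put $\Nm(c)=\det M(c)$. Then $M$ is a ring homomorphism, and $\Nm(c)\ne0$ for $c\ne0$. Also $\Nm(f(c))=f(\Nm(c))$, because $f$ carries a basis of $R$ to a basis.

Comparing ranks over $\Z[\Lambda]$ shows that any $n+1$ vectors of $W_{K'}$ are dependent over $R$. For a basis vector $e$, take a shortest relation
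\begin{equation}\label{E:relation}
\sum_{i=0}^rc_i\,f^i(e)=0,\qquad c_r\ne0,\quad 1\le r\le n .
\end{equation}
Some $c_i$ with $i<r$ is nonzero, so we may put
\[
\sigma(e)=\max_{i<r}\frac{\deg c_i-\deg c_r}{r-i}\ \in\ \frac1{n!}\Z .
\]
Applying $f^j$ to \eqref{E:relation} gives
\begin{equation}\label{E:recursion}
\deg f^{j+r}(e)\le\max_{1\le i\le r}\big(i\,\sigma(e)+\deg f^{j+r-i}(e)\big)\qquad(j\ge0).
\end{equation}

\begin{proposition}\label{P:specialize}
We have $s(K')=\max_i\sigma(e_i)$. Moreover, if $\ell$ is good for the action of $f$ on $\Lambda$, there is a power $q$ of $\ell$ such that $s(L)=s(K')$ for $L=K'K^q\cap N_H$.
\end{proposition}

\begin{proof}
Let $e$ be a basis vector for which $\sigma=\sigma(e)$ is largest. By \eqref{E:recursion}, $s(K')\le\sigma$. For every $q$ we have $K'\subset L$, so $s(L)\le s(K')$. Both claims therefore follow once we find $q$ with $s(L)\ge\sigma$.

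The vectors $e,f(e),\dots,f^{r-1}(e)$ are independent over $R$. Applying $M$ to their coordinates gives an $rd\times nd$ matrix over $\Z[\Lambda]$ of rank $rd$. Let $E_0$ be one of its nonzero maximal minors. Write $\bar c$ for the part of $c\in R$ of top degree, and apply Lemma~\ref{L:character} to
\[
E=E_0\prod_{c_i\ne0}\Nm(\bar c_i).
\]
We obtain a character $\theta$. Let $q$ be its order, and define a ring homomorphism
\[
\varrho\colon R\to M_d(\C[z^{\pm1}]),\qquad\varrho(g)=\theta(M(g))\,z^{\psi(g)}\quad(g\in F/K').
\]
It factors through $\Z[F/L]$. By the choice of $\theta$, if $c_i\ne0$ and $j\ge0$ then the matrix $\varrho(f^j(c_i))$ has degree $\deg c_i$ in $z$, and its leading coefficient is invertible.

Let $X_j$ be the $d\times nd$ matrix obtained by applying $\varrho$ to the coordinates of $f^j(e)$. Its degree in $z$ is at most $h_L(j)$, and
\begin{equation}\label{E:matrixrec}
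\sum_{i=0}^r\varrho(f^j(c_i))\,X_{j+i}=0\qquad(j\ge0).
\end{equation}
The matrix obtained by stacking $X_0,\dots,X_{r-1}$ has rank $rd$ over $\C(z)$, since at $z=1$ it has the minor $\theta(E_0)\ne0$.

Suppose that $s(L)<\sigma$, and choose an irrational $\tau$ between them. The maximum of $\deg c_i+i\tau$ is attained at a single index $i_0$. Since $\tau<\sigma$, we have $i_0<r$. By the rank statement there is $\xi\in\C(z)^{nd}$ for which the vectors $x_j=X_j\xi$ vanish for $j<i_0$ but not for all $j$.

Since $s(L)<\tau$, the numbers $\deg x_j-j\tau$ tend to $-\infty$. They attain their maximum at some $j_0$, and $j_0\ge i_0$. Now multiply \eqref{E:matrixrec}, for $j=j_0-i_0$, by $\xi$. The term with $i=i_0$ has degree $\deg c_{i_0}+\deg x_{j_0}$. Every other term has degree at most
\[
\deg c_i+\deg x_{j_0}+(i-i_0)\tau<\deg c_{i_0}+\deg x_{j_0}.
\]
So the sum is not zero, which is a contradiction.
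\end{proof}

The first inequality in the next proof is an ultrametric, semilinear analogue of an inequality of Bochi \cite{Bo}.

\begin{proposition}\label{P:stabilize}
$s(K(j)')=s(N')$ for all large $j$.
\end{proposition}

\begin{proof}
We claim that for $K=K(j)$ and every $m\ge1$,
\begin{equation}\label{E:bochi}
h_{K'}(mn)\le m\,s(K')+(n-1)\,h_{K'}(m).
\end{equation}
Apply the preceding discussion to $f^m$, whose growth rate is $m\,s(K')$. By Proposition~\ref{P:specialize}, the numbers $\sigma(e)$ for $f^m$ are at most $m\,s(K')$. So \eqref{E:recursion} and subadditivity give
\[
h_{K'}(mn)\le\max_{1\le i\le n}\big(i\,m\,s(K')+(n-i)\,h_{K'}(m)\big).
\]
The maximum occurs at $i=1$, because $m\,s(K')\le h_{K'}(m)$. This proves the claim.

Put $s=s(N')$, which is finite by Proposition~\ref{P:infinite}. Given $\epsilon>0$, choose $m$ with $h_{N'}(m)\le m(s+\epsilon)$. The coordinates of the vectors $f^{mn}(e_i)\in W_{N'}$ involve finitely many elements of $F/N'$. By Lemma~\ref{L:N}(2), these remain distinct in $F/K(j)'$ for large $j$. For such $j$,
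\[
h_{K(j)'}(mn)=h_{N'}(mn)\ge mns,\qquad h_{K(j)'}(m)\le m(s+\epsilon).
\]
Then \eqref{E:bochi} gives $s-(n-1)\epsilon\le s(K(j)')\le s$. Hence $s(K(j)')$ converges to $s$. It lies in the discrete set $\frac1{n!}\Z$, so it is eventually equal to $s$.
\end{proof}

\section{Main Results}\label{S:main}

\subsection{The fibered face}

We say that $f$ is \emph{$p$-cyclotomic} if it has homological spectral radius $1$ on every admissible $p$-cover, the trivial cover included. By Kronecker's theorem, all its eigenvalues on these covers are then roots of unity.

\begin{theorem}\label{T:face}
Let $f$ be pseudo-Anosov with $b_1(M_f)\ge2$. Then there is an admissible quotient $Q$ with $\Pi_Q=P$. If $f$ is $p$-cyclotomic, then $Q$ may be taken to be a $p$-group.
\end{theorem}

\begin{proof}
Let $w$ be a vertex of $P$. Choose a nonzero $\psi\colon H\to\Z$ whose maximum on $P$ is attained only at $w$. By Theorem~\ref{T:fried} there are distinct regular periodic points $o,o'$ on whose drifts $\psi$ is less than $\psi(w)$. Pass to a power of $f$ and normalize as in Section~\ref{S:growth}.

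Propositions~\ref{P:infinite}, \ref{P:stabilize} and~\ref{P:specialize} give $K=K(j)$ and a prime power $q$ with
\[
s(K'K^q\cap N_H)=s(K')=s(N')\ge\psi(w).
\]
The subgroup $K'K^q$ is characteristic of finite index and contains $N'$, so $Q_w=F/K'K^q$ is admissible. By \eqref{E:finite} and the choice of $o,o'$, the maximum of $\psi$ on $\Pi_{Q_w}$ is at least $\psi(w)$. By \eqref{E:contain}, this forces $w\in\Pi_{Q_w}$.

Let $Q$ be the image of $F$ in the product of the groups $Q_w$. Then $Q$ is admissible, and $\Pi_Q$ contains every vertex of $P$. So $\Pi_Q=P$.

If $f$ is $p$-cyclotomic, form the subgroups $K(j)$ with the prime $p$. Then $S_K$ is an admissible $p$-cover, so $p$ is good for the action of $f$ on $K/K'$. We may take $q$ to be a power of $p$, and then $Q$ is a $p$-group.
\end{proof}

\subsection{Eigenvalues off the unit circle}

We use the following theorem of Boyd \cite{Boyd}: an integral Laurent polynomial in several variables has Mahler measure $1$ if and only if it is, up to sign and a monomial, a product of cyclotomic polynomials evaluated at monomials.

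\begin{lemma}\label{L:rigid}
Suppose that $f$ is $p$-cyclotomic. Then $\Pi_Q=\Pi_1$ for every admissible $p$-group $Q$, and $\Pi_1$ has at most $-\chi(S)$ vertices.
\end{lemma}

\begin{proof}
Choose any $o,o'$ as in Section~\ref{S:growth}, and use the same power $f^k$ for $Q$ and for the trivial group.

Let $\theta$ be a character of $H$ of order $p^a$. The matrix $\theta(A_Q)$ describes the action of $f^k$ on a summand of the homology of the cover with deck group $Q\times H/p^aH$, punctured over $o'$ and taken relative to the points over $o$. These finitely many points contribute only roots of unity to the spectrum. Each component of that cover is covered by the admissible $p$-cover given by the image of $F$ in $Q\times H_1(S;\Z/p^a)$. By the transfer and \eqref{E:charpoly}, all roots of $\theta(\Delta_Q)$ have modulus at most $1$.

Characters of $p$-power order are dense among the unitary characters of $H$, so the same holds for every unitary $\theta$. As $\Delta_Q$ is monic in $t$, Jensen's formula shows that its Mahler measure is $1$. By Boyd's theorem, it is a product of cyclotomic polynomials in monomials, up to a unit. The extreme coefficients of each factor are $\pm1$. Hence reduction modulo $p$ does not change the Newton polytope of $\Delta_Q$. The same applies to $\Delta_1$.

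Since $Q$ is a $p$-group, $\mathbb F_p[Q]$ is filtered by the powers of its augmentation ideal, and $Q$ acts trivially on the successive quotients. Thus $\det(t-A_Q)\equiv\det(t-A_1)^{|Q|}$ modulo $p$, and the same congruence holds for the last two factors in \eqref{E:charpoly}. Cancelling these factors gives
\[
\Delta_Q\equiv\Delta_1^{|Q|}\pmod p .
\]
So the Newton polytope of $\Delta_Q$ is $|Q|$ times that of $\Delta_1$, and $\Pi_Q=\Pi_1$.

Finally, $\Delta_1$ is monic of degree $-\chi(S)$ in $t$. Each of its cyclotomic factors must involve $t$, so there are at most $-\chi(S)$ of them. The Newton polytope of each factor is a segment. So the cone of the Newton polytope of $\Delta_1$ at the vertex $t^{-\chi(S)}$ is spanned by at most $-\chi(S)$ vectors, and $\Pi_1$ is a cross-section of this cone.
\end{proof}

\begin{theorem}\label{T:radius}
Let $f$ be pseudo-Anosov, and suppose that some power of $f$ fixes a subspace of $H_1(S;\Q)$ of dimension at least $-\chi(S)$. Then for every prime $p$ there is an admissible $p$-cover on which $f$ has homological spectral radius greater than $1$.

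The same conclusion holds for every pseudo-Anosov $f$ with $b_1(M_f)\ge2$ and $\Pi_1\ne P$.
\end{theorem}

\begin{proof}
Suppose that $f$ is $p$-cyclotomic and $b_1(M_f)\ge2$. By Theorem~\ref{T:face} and Lemma~\ref{L:rigid}, we have $P=\Pi_1$, and this polytope has at most $-\chi(S)$ vertices. This proves the second statement.

For the first, the conclusion does not change when $f$ is replaced by a power. So we may assume from the start that $H$ has rank at least $-\chi(S)$. Since $P$ has nonempty interior, it then has at least $1-\chi(S)$ vertices. Hence $f$ is not $p$-cyclotomic.
\end{proof}

\begin{corollary}
Let $p$ be a prime. Every pseudo-Anosov map acts with infinite order on the homology of some admissible $p$-cover.
\end{corollary}

\begin{proof}
If it has infinite order on $H_1(S)$, take the trivial cover. Otherwise a power acts trivially on $H_1(S)$, whose rank exceeds $-\chi(S)$, and Theorem~\ref{T:radius} applies.
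\end{proof}

\begin{remark}\label{R:sharp}
We explain the relation with the Gassner representation; compare \cite{Mc1,D}. Let $D$ be a disk with $g$ holes, and put $E=\pi_1(D)$. The Gassner kernel consists of the pure braids acting trivially on $E/E''$ \cite{B}. Suppose that it is nontrivial. Then it contains a pseudo-Anosov braid \cite{I}, and this braid has finite order on the homology of every finite abelian cover. So the bound two in genus zero would be sharp.

Now attach a one-holed torus to each hole. This is one of McNeill's separating embeddings \cite{M}, and it gives a surface $S$ of genus $g$ with $E\subset F'$. The centralizer of a generator in $E/E''$ is the cyclic group it generates, so the zero-framed longitudes of a braid in the Gassner kernel lie in $E''\subset F'''$. The extension of this braid to $S$ therefore acts trivially on $F/F'''$. Its normal closure contains a pseudo-Anosov element of the Torelli group, and that element has finite order on the homology of every finite metabelian cover. So the bound three would be sharp as well.

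Consequently, lowering either bound for all surfaces concerned would prove that the Gassner representation is faithful for every number of strands.
\end{remark}

\end{document}
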